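# Newton polygons in complete families: the conjectures by Grothendieck and Koblitz over a projective base

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper is about the Newton polygons which can occur together in a *complete* family of abelian varieties in characteristic $p$.

Grothendieck proved that the Newton polygon can only rise under specialization, and conjectured that every rise occurs. Koblitz asked the same for sequences of specializations. Oort proved both conjectures in [17] and [18] by deforming a special fiber, so his answer is local.

On a complete base there is more to control. Completing a local family produces further special fibers, and by purity these lie on divisors which cannot simply be avoided. For elliptic curves the global statement is false, since a complete family is isotrivial.

We show that in every dimension $g\ge 2$ and every characteristic, Grothendieck's condition is the only condition over a complete curve. Assign a symmetric Newton polygon to every point of a complete curve over $\overline{\mathbb F}_p$, subject only to semicontinuity. After a finite cover, this assignment comes from a principally polarized abelian scheme. This is proved in Section 4.

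If the generic fiber is required to have no extra endomorphisms, exactly one new condition appears: each break point of the generic polygon must be lifted by some special fiber. We prove this in Section 5, where we also prescribe the special fibers themselves. For example, every nonordinary principally polarized abelian variety over $\overline{\mathbb F}_p$ of dimension at least two is the *only* nonordinary fiber of a complete family with full monodromy.

Section 6 gives a global form of Koblitz's conjecture. Let $g\geq 3$, and take any set of symmetric polygons which contains the supersingular one and has a different lowest member. We construct a complete subvariety of the moduli space, of dimension $n=\lfloor g/2\rfloor+1$, on which exactly these polygons occur. Every chain of at most $n$ steps in the set is realized on it by successive specializations. We do not classify all Newton stratifications of complete varieties of higher dimension.

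The construction of curves combines Artin's contraction theorem [1] with the fact that degree zero line bundles on curves over $\overline{\mathbb F}_p$ are torsion. This use of torsion is familiar from Wiegand [26] and from Moret-Bailly's work on Skolem problems [14]. Section 6 modifies the sequences of glued Hasse invariants introduced by Boxer [2] and by Goldring and Koskivirta [4]. The necessity of the condition on break points follows directly from theorems of Katz, de Jong and Pál. Earlier global results concern families of constant $p$-rank or constant Newton polygon; see [15] and [24].

## 1. Definitions and notation

We work over $k=\overline{\mathbb F}_p$. Fix a prime $\ell\ge5$ different from $p$, and an integer $N\ge3$ prime to $p\ell$.

(1.1) A *complete curve* is smooth, projective and connected. A *family* is a principally polarized abelian scheme. A family of relative dimension $g$ over an integral variety has *full monodromy* if the Galois group of the function field acts on the $\ell$-adic Tate module with image $\mathrm{Sp}_{2g}(\mathbb Z_\ell)$. Since $\ell\ge5$, it is enough to check this modulo $\ell$.

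We write $\mathcal A$ for the moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure. Its minimal compactification is $\mathcal A^*$, with ample Hodge line bundle $\omega$. The cover of level $N\ell$ is $\mathcal A'\to\mathcal A$.

(1.2) *Newton polygons.* We use the conventions of [17]. Thus $\gamma\prec\beta$ means that the end points agree and that $\gamma$ lies on or above $\beta$. The supersingular polygon is $\sigma$, and $\beta^t$ is the dual of $\beta$. A *break point* is a vertex other than an end point.

Let $\gamma\prec\beta$, and let $b$ be a break point of $\beta$. We say that $\gamma$ *lifts* $b$ if $b$ is strictly below $\gamma$. Otherwise $b$ is also a break point of $\gamma$. If $\gamma\ne\beta$, then $\gamma$ lifts some break point.

Let $\beta_b$ be the lower convex hull of the lattice points on or above $\beta$, with $b$ removed. When working with symmetric polygons, we remove the mirror image of $b$ as well. Then $\gamma$ lifts $b$ if and only if $\gamma\prec\beta_b$. The removed points are extreme, so they are the only lattice points lost in passing from $\beta$ to $\beta_b$.

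(1.3) *Newton polygon strata.* For symmetric $\xi$, let $W_\xi\subset\mathcal A$ be the reduced closed locus where the polygon is $\prec\xi$. We use the following results.

- The stratum $W_\xi$ is nonempty and of pure codimension
$$\#\{(x,y)\in\mathbb Z^2\mid 0<x\le g,\ 0\le y<\xi(x)\}.$$
At its generic points the polygon is $\xi$ and the $a$-number is at most one [17], [18].
- It is smooth at the points with $a\le1$ [17, (3.4), (3.5)].
- If $\xi\ne\sigma$, then $W_\xi$ and its inverse image in $\mathcal A'$ are irreducible [3].

In particular, the locus in $W_\xi$ where the polygon differs from $\xi$ is the union of the divisors $W_{\xi_b}$.

The strata in the deformation space of an unpolarized $p$-divisible group are also equidimensional, with codimension given by the analogous count of lattice points [18]. There too, passing from $\beta$ to $\beta_b$ lowers the dimension by one.

(1.4) *Purity.* Consider a $p$-divisible group over an integral variety, and a break point $b$ of its generic polygon. The locus where $b$ is lifted is empty or of pure codimension one. This is Yang's refinement [27] of the theorem of de Jong and Oort [7].

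(1.5) *Ekedahl–Oort strata.* The isomorphism types $w$ of the $p$-kernel give quasi-affine strata $S_w\subset\mathcal A$, of pure dimension denoted $|w|$; see [16].

They extend to a stratification of $\mathcal A^*$ by sets $S_w^*$. A boundary point of toric rank $t$ receives the type of its abelian part plus $t$ ordinary factors. Hence
$$\dim(S_w^*\setminus S_w)\le |w|-g.$$
The closure of $S_w^*$ lies in the union of $S_w^*$ and strata with smaller $|w|$. On this closure, a positive power of $\omega$ has a section $h_w$ whose nonvanishing locus is exactly $S_w^*$; see [2], [4].

Types correspond to elementary sequences $\varphi$, with $|w|=\sum_{i=1}^g\varphi(i)$. A stratum is supersingular if $\varphi(\lceil g/2\rceil)=0$; see [3, §4]. Since $\varphi$ is nondecreasing, *every stratum with $|w|\le\lfloor g/2\rfloor$ is supersingular*.

Let $w(\xi)$ be the type of the minimal $p$-divisible group with polygon $\xi$. On the *central stream* $S_{w(\xi)}$ the polygon is everywhere $\xi$ [20]. For $\xi\ne\sigma$, this stratum and its inverse image in $\mathcal A'$ are irreducible [3]. Write $Y_\xi$ for its closure in $\mathcal A^*$. Harashita [5] proved that $\eta\prec\xi$ implies $Y_\eta\subset Y_\xi$.

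(1.6) *Gluing and extending sections.* Let a reduced projective scheme be a finite union of reduced closed subschemes. Sections of a line bundle on these subschemes, agreeing pointwise on the overlaps, glue after being raised to a sufficiently high $p$-power; compare [10, §1].

Next let $Z$ be a reduced closed subscheme of a projective variety $X$, let $L$ be ample, and let $t\in H^0(Z,L)$. For $q\gg0$, the section $t^q$ extends to $X$, and the sections of $I_Z\otimes L^q$ embed $X\setminus Z$ in projective space. The Bertini theorems therefore apply on $X\setminus Z$ to the zero locus of a *general extension* of $t^q$.

## 2. Curves which meet a boundary at prescribed points

(2.1) PROPOSITION. *Let $X$ be a normal integral projective variety of dimension $d\ge2$. Let $D\subsetneq X$ be closed, with components $D_1,\dots,D_m$ of codimension one. Let $x_1,\dots,x_r\in D(k)$, not necessarily distinct, with $r\ge\max(m,1)$ and $x_i\in D_i$ for $i\le m$.*

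*There are a complete curve $C$, distinct points $z_1,\dots,z_r\in C$, and a morphism $f:C\to X$ with*
$$f^{-1}(D)=\{z_1,\dots,z_r\},\qquad f(z_i)=x_i.$$

*Suppose moreover that $U\subset X$ is open and contains $X\setminus D$ and all $x_i$. Given a connected finite étale cover $U'\to U$, we can arrange that $C\times_UU'$ is connected.*

*Proof. First step: a surface.* Let $X_1$ be the normalized blow-up of $X$ at the points $x_i$. Let $S$ be the intersection of $d-2$ general very ample divisors on $X_1$. By the Bertini theorems, $S$ is normal and irreducible, and $S\times_XU'$ is irreducible.

The strict transform of $D_i$ meets $S$ in an irreducible curve $\Gamma_i$. The fiber over $x_i$ is a nonempty divisor on this strict transform, so $\Gamma_i$ has a point over $x_i$. Every other curve in $S$ lying over $D$ is contracted to a point of $X$.

Choose a resolution $S_0\to S$ on which the inverse image $\Delta_0$ of $D$ is a simple normal crossings divisor, and on which the strict transforms of the $\Gamma_i$ are disjoint. We keep their names. The remaining components of $\Delta_0$ are contracted by the generically finite map from $S_0$ to its image in $X$. Their intersection matrix is therefore negative definite.

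Choose distinct points $y_i\in\Delta_0$ over $x_i$, with $y_i\in\Gamma_i$ for $i\le m$.

*Second step: making the boundary negative.* Let $n$ be a positive integer. For $i\le m$, perform $n$ successive blow-ups, each at the point of the strict transform of $\Gamma_i$ over $y_i$. For $i>m$, blow up $y_i$ once. Call the result $\pi:S_n\to S_0$, and let $E_i$ be the last exceptional curve over $y_i$. Let $R$ be the union of all components of $\pi^{-1}(\Delta_0)$ other than $E_1,\dots,E_r$.

CLAIM. *For $n\gg0$ the intersection matrix of $R$ is negative definite.*

Let $e_{ij}$ be the total transforms of the successive exceptional curves over $y_i$. They are mutually orthogonal, have square $-1$, and contain $E_i$ with multiplicity one. A real divisor $B$ supported on $R$ can be written
$$B=\pi^*B_0+\sum c_{ij}e_{ij},$$
with $B_0$ supported on $\Delta_0$.

For $i\le m$, let $a_i$ be the coefficient of $\Gamma_i$ in $B_0$. Let $b_i$ be the coefficient of the other component through $y_i$, or zero if there is none. The coefficient of $E_i$ in $B$ vanishes, so
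$$na_i+b_i+\sum_jc_{ij}=0.$$
The Cauchy–Schwarz inequality gives
$$B^2\le B_0^2-\sum_{i\le m}\frac{(na_i+b_i)^2}{n}.$$

Suppose that for infinitely many $n$ there is $B\ne0$ with $B^2\ge0$. Then $B_0\ne0$, and we scale its coefficient vector to have norm one. The inequality shows that $B_0^2\ge0$ and that $a_i\to0$ as $n\to\infty$. A limit of these $B_0$ is thus a nonzero divisor of nonnegative square, supported on the contracted components of $\Delta_0$. This contradicts the first step and proves the claim.

*Third step: the curve.* Fix such an $n$. Since $k=\overline{\mathbb F}_p$, Artin's theorem [1, Th. 2.9] contracts $R$ to a finite subset $F$ of a normal projective surface $\bar S$, with $S_n\setminus R=\bar S\setminus F$.

Let $\bar E$ be the reduced image of $\bigcup E_i$, and choose $z_i\in E_i\setminus R$. Both $\bar S$ and $\bar E$ are smooth at $z_i$. Take an ample line bundle $L$ on $\bar S$, and let $d_i>0$ be its degree on the image of $E_i$. The line bundle
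$$L|_{\bar E}\otimes\mathcal O_{\bar E}\Big(-\sum d_iz_i\Big)$$
has degree zero on every component. It is a $k$-point of a group scheme of finite type, and hence is torsion. So a power of $L$ has a section $t$ on $Z=\bar E\cup F$ whose zero set is $\{z_1,\dots,z_r\}$.

Let $C$ be the zero scheme of a general extension of a high power of $t$, as in (1.6). It avoids $F$ and is smooth outside $Z$. It is smooth at each $z_i$ too, because we may add sections which generate the ideal of $Z$ there. Being ample, it is connected. Hence $C$ is a complete curve in $S_n\setminus R$, and its map to $X$ has the required properties.

Finally, $\bar S\setminus F$ maps to $U$, and the pullback of $U'$ to it is irreducible. Normalize $\bar S$ in this cover. The inverse image of $C$ is an ample divisor on an irreducible projective surface, so it is connected. It equals $C\times_UU'$. □

## 3. Projective parameter spaces

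(3.1) LEMMA. *Let $W_\xi^*$ be the closure of $W_\xi$ in $\mathcal A^*$. Then $W_\xi^*\setminus W_\xi$ has codimension at least $g$ in $W_\xi^*$.*

*Proof.* A boundary point is the limit of a semistable abelian variety over a complete discretely valued field, with polygon $\prec\xi$. Let $t>0$ be its toric rank. By Raynaud uniformization, its polygon consists of $t$ ordinary factors and the generic polygon of an abelian scheme of dimension $g-t$. The special fiber of that scheme gives the boundary point.

Thus $\xi$ is obtained from a polygon $\xi'$ by adding $t$ ordinary factors, and the point lies in $W_{\xi'}$. Adding ordinary factors does not change the codimension in (1.3). Hence $\dim W_{\xi'}\le\dim W_\xi-g$. □

(3.2) Let $\beta$ be a polygon of height $h$ and dimension $d$ which is not straight and has all slopes less than $\frac12$. Choose an imaginary quadratic field $K$ in which $p$ splits as $\mathfrak p\bar{\mathfrak p}$.

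Let $\mathcal U$ be the moduli space of principally polarized abelian varieties $A$ of dimension $h$, with level $N$ structure and an action of $\mathcal O_K$. We require that the Rosati involution induce complex conjugation, and that $G=A[\mathfrak p^\infty]$ have dimension $d$. This space is finite over the Siegel moduli space.

We have $A[p^\infty]=G\times G^t$. By Serre–Tate theory, the completion of $\mathcal U$ at a point is the deformation space of $G$. Let $U_\beta\subset\mathcal U$ be the closed locus where the polygon of $G$ is $\prec\beta$. It is nonempty by [25]; see also [11].

(3.3) LEMMA. *Every irreducible component $V$ of $U_\beta$ is projective, and every $\gamma\prec\beta$ is the polygon of $G$ at some point of $V$.*

*Proof.* In a semistable degeneration with nonzero toric part, the period lattice is a nonzero $\mathcal O_K$-module. It gives $G$ a nonzero étale quotient, and hence a slope $1$. This does not occur on $U_\beta$, so $V$ is projective.

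We next show that $V$ contains a point with straight polygon. If the polygon is not constant on $V$, then by (1.4) and (1.3), $V$ contains a component of some $U_{\beta_b}$. Repeating this, we reach a projective component $V'$ of some $U_\zeta$ on which the polygon is constant.

Choose $v\in V'$ on no other component of $U_\zeta$. The central leaf through $v$, where $G$ is geometrically isomorphic to $G_v$, is closed in the locus with polygon exactly $\zeta$ [19]. Its components through $v$ therefore are closed in $V'$, and are projective. They map finitely into one quasi-affine Ekedahl–Oort stratum, so they have dimension zero. But the central leaf in the deformation space has dimension $\sum_{i<j}|\lambda_i-\lambda_j|$, where the $\lambda_i$ are the slopes with multiplicity [21]. Hence $\zeta$ is straight.

Now suppose $\gamma\ne\beta$, and let $b$ be a break point lifted by $\gamma$. The straight polygon lifts $b$ too. By (1.4) and (1.3), $V$ contains a component of $U_{\beta_b}$. Since $\gamma\prec\beta_b$, induction on the dimension finishes the proof. □

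(3.4) COROLLARY. *Let $\beta$ be either*

(s) *a symmetric polygon of height at least four, other than $\sigma$, or*

(u) *a polygon as in* (3.2).

*There are an integral projective variety $V$, an open subset $V^\circ$ with complement of codimension at least two, and a family over $V^\circ$ as follows. Its polygon at $v$ is $\gamma_v$ in case* (s) *and $\gamma_v+\gamma_v^t$ in case* (u), *where $\gamma_v\prec\beta$ and equality holds generically. Moreover:*

(a) *Every $\gamma\prec\beta$ occurs as $\gamma_v$.*

(b) *If $V'\subset V$ is a prime divisor on which generically $\gamma_v\ne\beta$, then there is a break point $b$ such that every $\gamma\prec\beta_b$ occurs on $V'\cap V^\circ$.*

*In case* (s) *only symmetric $\gamma$ are considered.*

*Proof.* In case (s), take $V=W_\beta^*$ and $V^\circ=W_\beta$, and use (1.3) and (3.1). In case (u), take a component of $U_\beta$ for both $V$ and $V^\circ$, and use (3.3).

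In either case, $V'\cap V^\circ$ is a component of the stratum for some $\beta_b$. The same results apply to it, unless $\beta_b$ is straight, in which case (b) is clear. □

## 4. The conjecture by Grothendieck over a complete curve

(4.1) THEOREM. *Let $g\ge2$, let $C$ be a complete curve, and let $\xi$ be a symmetric polygon of height $2g$. For each $c\in C(k)$ let a symmetric polygon $\nu(c)\prec\xi$ be given, equal to $\xi$ for all but finitely many $c$.*

*There are a finite morphism of complete curves $\pi:C'\to C$ and a family over $C'$ whose polygon at every $c'\in C'(k)$ is $\nu(\pi(c'))$.*

*Proof.* If $\nu$ is constant, take a constant family, which exists by [17, (5.4)]. Assume that it is not constant. Call $c$ *special* if $\nu(c)\ne\xi$.

Cut $\xi$ at the break points which no $\nu(c)$ lifts. These points form a symmetric set, and they cut every $\nu(c)$ into corresponding pieces. We obtain pieces $\beta_1,\dots,\beta_e$ with slopes less than $\frac12$, their duals, and possibly a symmetric middle piece $\beta_0$.

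If $\beta_0$ is not straight, its height is at least four. Indeed, a nonstraight piece of height two has slopes $0$ and $1$, so it would be all of $\xi$.

For each nonstraight $\beta_j$, take $V_j$ and its family from (3.4). On a straight piece all $\nu(c)$ agree with $\xi$. For such a piece, let $V_j$ be a point carrying a principally polarized abelian variety with polygon $\beta_j+\beta_j^t$, or $\beta_0$ if $j=0$.

Put $V=\prod V_j$. The product family over $V^\circ=\prod V_j^\circ$ has generic polygon $\xi$. Some piece is not straight, so $\dim V\ge1$.

Let $D\subset C\times V$ be the closed set of pairs $(c,v)$ such that $c$ is special, or $v\notin V^\circ$, or the polygon at $v$ differs from $\xi$. Call $(c,v)\in D$ *good* if $v\in V^\circ$ and the polygon at $v$ is $\nu(c)$.

Every component of $D$ of codimension one contains a good point. For $\{c\}\times V$, this follows from (3.4)(a). Any other such component comes from a divisor $V'\subset V_j$ as in (3.4)(b). The associated break point of $\beta_j$ is lifted by some $\nu(c)$, by the way we cut $\xi$. Apply (b) to the $j$-th piece of $\nu(c)$, and (a) to its other pieces.

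Normalize $C\times V$. On each divisorial component of the inverse image of $D$, choose a point over a good point. Proposition (2.1) gives a morphism $C'\to C\times V$ for which the inverse image of $D$ is finite, nonempty, and maps to good points.

Its first projection $\pi$ takes both special and nonspecial values, so it is finite. Its second projection lands in $V^\circ$. The pullback of the product family has the required polygons. □

(4.2) COROLLARY. *For $g\ge2$, a nonempty set of symmetric polygons of height $2g$ is the set of polygons of a family over a complete curve if and only if it has a lowest member.* □

## 5. Monodromy and special fibers

(5.1) THEOREM. *Let $g\ge2$, and let $\Sigma$ be a set of symmetric polygons of height $2g$ with lowest member $\xi\ne\sigma$. The following are equivalent.*

(1) *$\Sigma$ is the set of polygons of a family over a complete curve with full monodromy.*

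(2) *$\Sigma$ is the set of polygons of a family over a complete curve whose geometric generic fiber has endomorphism ring $\mathbb Z$.*

(3) *Every break point of $\xi$ is lifted by some member of $\Sigma$.*

(5.2) THEOREM. *Let $\xi$ be symmetric, with $\dim W_\xi\ge\dim W_\sigma+2$. Let $b_1,\dots,b_m$ be its break points with abscissa at most $g$. Let $A_1,\dots,A_r$, with $r\ge m$, be principally polarized abelian varieties over $k$, repetitions being allowed. Suppose that their polygons are $\prec\xi$ and different from $\xi$, and that the polygon of $A_i$ lifts $b_i$ for $i\le m$.*

*There is a family over a complete curve, with full monodromy, whose polygon is $\xi$ except at exactly $r$ points. The polarized fibers at these points are $A_1,\dots,A_r$.*

*Proof of* (5.1). An open subgroup of $\mathrm{Sp}_{2g}(\mathbb Z_\ell)$ commutes only with scalars, so (1) implies (2).

Suppose that a family $A\to C$ has a break point which is nowhere lifted. Descend the family to a finite field. The break point is common to all fibers. By Katz's slope filtration theorem ([8]; see [9, Th. 4.1]), the Dieudonné $F$-isocrystal has a nonzero proper subobject. This subobject is overconvergent because $C$ is complete.

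The overconvergent Dieudonné $F$-isocrystal is semisimple by Pál [22]. Its endomorphism algebra is $\mathrm{End}(A)\otimes\mathbb Q_p$ by de Jong's theorem; see [6], [22]. This algebra therefore contains a nontrivial idempotent. So (2) implies (3).

Assume (3). Let $X$ be the normalization of $W_\xi^*$, which has dimension at least two. Let $U\subset X$ be the inverse image of $W_\xi$, and put $U'=U\times_{\mathcal A}\mathcal A'$. This cover is connected by (1.3). Let $D$ be the complement in $X$ of the locus in $U$ with polygon $\xi$.

By (3.1), every divisorial component of $D$ maps onto the closure of a component of some $W_{\xi_b}$. By (3), some $\eta\in\Sigma$ satisfies $\eta\prec\xi_b$. Either $W_{\xi_b}$ is irreducible, or $\eta=\xi_b=\sigma$. In both cases, the given component of $D$ contains a point of $U$ with polygon $\eta$.

Choose such a point on every divisorial component. Add points of $U$ until every member of $\Sigma\setminus\{\xi\}$ is represented, and apply (2.1). The resulting family has exactly the polygons in $\Sigma$. Its cover of level $\ell$ is connected, so it has full monodromy. □

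*Proof of* (5.2). Keep $X$, $D$ and $U'$ as above. The dimension hypothesis says that no $\xi_{b_i}$ is supersingular. By (1.3), each $W_{\xi_{b_i}}$ is irreducible, and $W_\xi$ is smooth at its generic point. Hence exactly one divisor $D_i\subset X$ lies over it, and $D_1,\dots,D_m$ are all the divisorial components of $D$.

Give $A_i$ a level structure, and choose $x_i\in X$ over its moduli point. For $i\le m$ this moduli point lies in $W_{\xi_{b_i}}$, so we can take $x_i\in D_i$. Now apply (2.1). □

(5.3) COROLLARY. *Every nonordinary principally polarized abelian variety over $k$ of dimension $g\ge2$ is the unique nonordinary fiber of a family over a complete curve with full monodromy.*

*Proof.* The ordinary polygon has one break point, and every other polygon lifts it. Apply (5.2) with $r=1$. □

## 6. The conjecture by Koblitz over a complete base

Koblitz [12] asked for successive specializations realizing a given chain of polygons. Here we realize many chains at once on a complete variety, with no polygons other than those requested.

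(6.1) THEOREM. *Let $1\le n\le\min(\lfloor g/2\rfloor+1,\ g-1)$. Let $\Sigma$ be a set of symmetric polygons of height $2g$ which contains $\sigma$ and has a lowest member $\xi\ne\sigma$. There is a complete irreducible subvariety $Z\subset\mathcal A$ of dimension $n$ such that:*

(a) *The family over $Z$ has full monodromy.*

(b) *The set of polygons on $Z$ is exactly $\Sigma$.*

(c) *For every strict chain $\xi=\xi_0\succ\xi_1\succ\dots\succ\xi_m$ in $\Sigma$ with $m\le n$, there are irreducible closed subsets $Z=T_0\supset T_1\supset\dots\supset T_m$ with generic polygons $\xi_0,\dots,\xi_m$.*

In (c), as in the Introduction, steps are counted from the lowest member.

*Proof.* We use the notation of (1.5). Put $X=Y_\xi$ and $c=\dim X$, and let $\Sigma'=\Sigma\setminus\{\xi,\sigma\}$. Then $c\ge n$. For $\eta\in\Sigma'$ we have $Y_\eta\subset X$ and $n\le|w(\eta)|<c$. Define reduced closed subsets
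$$X_j=X\cap\bigcup_{|w|\le j}S_w^*.$$
The set $X_{n-1}$ has dimension at most $n-1$. It lies in $\mathcal A$ and is supersingular.

*First step: equations.* For each $\eta\in\Sigma'$, choose a general section $s_\eta$ of a very ample power of $\omega$. Put
$$u_w=\begin{cases}h_ws_\eta&\text{if }w=w(\eta)\text{ with }\eta\in\Sigma',\\ h_w&\text{otherwise.}\end{cases}$$

Fix $j$ with $n\le j<c$. Within $X$, the closures of the strata with $|w|=j$ meet one another only in $X_{j-1}$, where the $u_w$ vanish. By (1.6), suitable powers of these $u_w$ glue with the zero section on $X_{j-1}$ to a section on $X_j$. Let $f_j$ be a general extension to $X$ of a high power of this section. We choose $f_n,\dots,f_{c-1}$ in this order, and define
$$Z=\{f_n=\dots=f_{c-1}=0\}\subset X.$$
These are sections of ample bundles. So $Z$ is nonempty, and all its components have dimension at least $n$.

The choice of $f_j$ is free outside $X_j$. We can therefore arrange the following.

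$(*)$ Let $P$ be $X\cap S_w$ or $X\cap(S_w^*\setminus S_w)$. Any collection of the equations $s_\eta=0$, together with the equations $f_j=0$ for $n\le j<|w|$, lowers the dimension of $P$ by at least the number of equations.

By Bertini's irreducibility theorem, we can also arrange that $Z\cap S_{w(\xi)}$ and its inverse image in $\mathcal A'$ are irreducible of dimension $n$.

*Second step: the strata which meet $Z$.* Suppose $Z$ meets $S_w^*$, with $n\le|w|<c$. At a point of the intersection, $f_{|w|}$ vanishes but $h_w$ does not. Hence $w=w(\eta)$ for some $\eta\in\Sigma'$, and $s_\eta$ vanishes at that point.

By $(*)$, the intersection $Z\cap S_w$ has dimension at most $n-1$. The part of $Z$ in $S_w^*\setminus S_w$ has dimension at most $n-1-g$, so it is empty. Similarly, the part of $Z$ in $S^*_{w(\xi)}\setminus S_{w(\xi)}$ has dimension at most $n-g$, and is empty.

Thus $Z$ lies in $\mathcal A$, and every polygon on it belongs to $\Sigma$. The complement of $Z\cap S_{w(\xi)}$ in $Z$ has dimension at most $n-1$, so it contains no component of $Z$. It follows that $Z$ is irreducible of dimension $n$, and that (a) holds.

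*Third step: chains.* First suppose $\xi_m\ne\sigma$. For $0\le i\le m$, put
$$Z_i=Z\cap Y_{\xi_i}\cap\{s_{\xi_1}=\dots=s_{\xi_i}=0\}.$$
These sets decrease with $i$, by Harashita's theorem.

Write $d_i=\dim Y_{\xi_i}$. On $Y_{\xi_i}$, the sections $f_j$ with $j>d_i$ vanish identically. For $i>0$, the section $f_{d_i}$ vanishes there wherever $s_{\xi_i}$ does. So $Z_i$ is cut out of $Y_{\xi_i}$ by the $i+d_i-n$ sections
$$s_{\xi_1},\dots,s_{\xi_i},\quad f_n,\dots,f_{d_i-1}.$$
It is therefore nonempty, and each of its components has dimension at least $n-i$.

A point of $Z_i$ outside $S_{w(\xi_i)}$ lies either in $X_{n-1}$, or in a smaller stream $S_{w(\eta)}$ where the additional section $s_\eta$ vanishes. By $(*)$, these points form a set of dimension at most $n-i-1$. Hence every component of $Z_i$ has generic polygon $\xi_i$.

Choose a component $T_m$ of $Z_m$, then a component $T_{m-1}$ of $Z_{m-1}$ containing it, and so on. This proves (c) when $\xi_m\ne\sigma$.

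Now suppose $\xi_m=\sigma$, and write $Y=Y_{\xi_{m-1}}$. Gluing powers of the $h_w$ alone shows that $Y\cap X_{j-1}$ is the zero set of a section of an ample bundle on $Y\cap X_j$. Hence $\dim(Y\cap X_{n-1})\ge n-1$.

The $m-1\le n-1$ sections $s_{\xi_1},\dots,s_{\xi_{m-1}}$ therefore have a common zero on $Y\cap X_{n-1}$. This is a supersingular point of $Z_{m-1}$. Take it for $T_m$, and choose the other $T_i$ as before. This proves (c).

The chains with $m=1$ show that every member of $\Sigma$ occurs, which completes (b). □

(6.2) *Example.* For $g\ge3$ there is a complete subvariety of $\mathcal A$ of dimension $\lfloor g/2\rfloor+1$, with full monodromy, all of whose points are ordinary or supersingular.

(6.3) *Remark.* Some restrictions in (6.1) are necessary. Complete subvarieties of $\mathcal A$ have dimension at most $g(g-1)/2$ [23]. So for $g=2$ and $g=3$, the chain of all symmetric polygons is not realized on any complete base.

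Also, (c) can fail if $\sigma$ is left out of $\Sigma$. If $\Sigma=\{\xi_0,\xi_1,\xi_2\}$, a break point of $\xi_0$ which is lifted by neither $\xi_1$ nor $\xi_2$ already prevents (c) from holding together with (a) on a surface. To see this, restrict to a general ample curve and apply (5.1).

We do not know whether the bound $\lfloor g/2\rfloor+1$ is optimal for large $g$.
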